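\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GaL}{\Gamma L}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fail}{fail}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
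\newcommand{\ol}{\overline}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\title{The Existence of Point-Transitive $q$-Steiner Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$t$-$(d,k,\lambda)_q$ design} is a set of $k$-dimensional subspaces of $\F_q^d$ covering every $t$-dimensional subspace exactly $\lambda$ times. It is a \emph{$q$-Steiner system} if $\lambda=1$. Hawtin and Lansdown proved that a non-trivial design with $t\geq2$ is never block-transitive. We prove that point-transitive $q$-Steiner systems exist for every prime power $q$ and all $2\leq t<k$. For fixed $q,t,k,\lambda$ and large $d$ coprime to $kt$, the usual divisibility conditions suffice for a design invariant under a Singer cycle, and under its normaliser if $d$ is prime. Conversely, in large dimension a point-transitive group of a $q$-Steiner system is one-dimensional semilinear. Finally, for every $t$ and $q$ we construct infinite families of non-trivial designs with constant $\lambda$ and a bounded number of block orbits.
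\end{abstract}

\section{Introduction and preliminaries}

Replacing finite sets by finite vector spaces, and subsets by subspaces, turns a block design into a \emph{subspace design}. Thus a $t$-$(d,k,\lambda)_q$ design consists of $k$-dimensional subspaces of $\F_q^d$ that cover each $t$-dimensional subspace $\lambda$ times (see Definition~\ref{def:design}). Those with $\lambda=1$ are the \emph{$q$-Steiner systems}. The subject goes back to Cameron \cite{Cam} and Delsarte \cite{Del76}, and is surveyed in \cite{BKW}.

Most concrete examples were found by prescribing a \emph{Singer cycle}, which permutes the points (the $1$-dimensional subspaces) in a single cycle. This is so for the $2$-designs of Thomas \cite{Tho}, Suzuki \cite{Suz}, and Buratti and Naki\'c \cite{BN}. It is also so for the $2$-$(13,3,1)_2$ designs of Braun et al.~\cite{BEOVW}, who asked for infinite families of $q$-Steiner systems and suggested difference methods as a source. On the other hand, Fazeli, Lovett and Vardy \cite{FLV} proved that non-trivial subspace designs exist for all $t$, and Keevash, Sah and Sawhney \cite{KSS} proved the same for $q$-Steiner systems. These two theorems do not prescribe any automorphisms.

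How symmetric can a subspace design be? Hawtin and Lansdown \cite{HL} showed that a non-trivial design with $t\geq2$ cannot be block-transitive, while observing that most known examples are point-transitive. To our knowledge, $2$-$(13,3,1)_2$ has remained the only parameter set with $t\geq2$ for which a non-trivial point-transitive $q$-Steiner system is known. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power and $2\leq t<k$. For infinitely many $d$ there exists a $t$-$(d,k,1)_q$ design invariant under a Singer cycle, and hence point-transitive.
\end{theorem}

When $d$ is coprime to $kt$ we obtain an exact criterion. The \emph{admissible} parameters are those satisfying the standard divisibility conditions \eqref{eq:adm}.

\begin{theorem}\label{thm:coprime}
Fix $q$, $\lambda$ and $2\leq t<k$. For all sufficiently large $d$ coprime to $kt$, a $t$-$(d,k,\lambda)_q$ design invariant under a Singer cycle exists if and only if the parameters are admissible. If $d$ is also prime, the design can be chosen invariant under the normaliser in $\PGL_d(q)$ of the Singer group.
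\end{theorem}

For example, for every $q$ and $k\geq3$, designs with parameters $2$-$(d,k,1)_q$ and the type of group used in \cite{BEOVW} exist for all large primes $d\equiv1\pmod{k(k-1)}$. No essentially different point-transitive group can occur.

\begin{theorem}\label{thm:converse}
Let $2\leq t<k$ and let $d$ be sufficiently large in terms of $k$. The stabiliser in $\GaL_d(q)$ of a point-transitive $t$-$(d,k,1)_q$ design lies in $\GaL_1(q^d)$, for a suitable field structure on $\F_q^d$.
\end{theorem}

For a suitable constant $\lambda>1$ the groups can be far larger. The next result shows that, for every $t$, the theorem of Hawtin and Lansdown does not extend from one block orbit to boundedly many, even if finitely many exceptions are allowed.

\begin{theorem}\label{thm:orbits}
Let $q$ be a prime power, $t\geq2$ and $k\geq5t$. There is a $\lambda$ such that, for all sufficiently large $l$ and all $m\geq1$, some non-trivial $t$-$(lm,k,\lambda)_q$ design is invariant under $\GL_m(q^l)$. The number of orbits of this group on blocks is bounded independently of $m$.
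\end{theorem}

The closest earlier result is due to Itoh \cite{Ito}, who constructed designs admitting $\SL_m(q^l)$ with $t=2$ and $k=3$. See Wu, Zhou and Wang \cite{WZW} for recent work with these groups, also for $t=2$. Our thresholds are not explicit, and we do not determine all the possible dimensions $d$ having a factor in common with $kt$.

Theorems~\ref{thm:main} and~\ref{thm:coprime} are proved by solving the orbit incidence (Kramer--Mesner) equations over $\Z$, and then showing that an integral solution implies a design. The second part uses absorption. Its outline is that of Keevash \cite{Kee} and Delcourt and Postle \cite{DP}, with subspace exchanges as in \cite{KSS} and regularity boosting as in \cite{GKLO}. For approximate invariant designs on sets, see Chee \cite{Che}. A central step of \cite{Kee} and \cite{KSS} uses random images of a fixed configuration under the full symmetric or linear group, and this destroys invariance under a Singer cycle. We replace that step by Lemma~\ref{lem:generate}. Its proof combines a finite difference identity with self-correction in the manner of \cite{BLR} and the sampling argument of \cite{KKT}. Only Theorem~\ref{thm:converse} depends on the classification of finite simple groups.

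Section~\ref{sec:designs} states the results on designs and matchings that we quote, and Section~\ref{sec:singer} sets up the action of a Singer group. Integral solutions are found in Section~\ref{sec:integral} and absorbers are built in Section~\ref{sec:absorbers}. The four theorems are proved in Section~\ref{sec:main}.

\subsection{Subspace designs}\label{sec:designs}

Write $[a]=(q^a-1)/(q-1)$, so that $\gcd([a],[b])=[\gcd(a,b)]$, and write $\binom ab_q$ for the number of $b$-subspaces of $\F_q^a$. Subspaces, dimensions and linear maps are over $\F_q$ unless another field is named.

\begin{definition}\label{def:design}
Let $t<k<d$. A \emph{$t$-$(d,k,\lambda)_q$ design} is a pair $(V,\B)$, where $V\cong\F_q^d$ and $\B$ is a set of $k$-subspaces of $V$, such that every $t$-subspace lies in exactly $\lambda\geq1$ members of $\B$. It is \emph{trivial} if $\B$ contains all $k$-subspaces, and \emph{point-transitive} if the stabiliser of $\B$ in $\GaL_d(q)$ is transitive on points.
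\end{definition}

In particular, blocks are not repeated. For $0\leq i\leq t$, the number of blocks through an $i$-subspace is
\begin{equation}\label{eq:adm}
\lambda_i=\lambda\binom{d-i}{t-i}_q\Big/\binom{k-i}{t-i}_q .
\end{equation}
The parameters are \emph{admissible} if all the $\lambda_i$ are integers.

\begin{theorem}[{\cite[Theorem 1.4]{KSS}}]\label{thm:KSS}
For fixed $q,t,k,\lambda$ and sufficiently large $d$, a $t$-$(d,k,\lambda)_q$ design exists whenever the parameters are admissible.
\end{theorem}

\begin{theorem}[Kantor \cite{Kan}]\label{thm:Kantor}
For $1\leq t<k$, the square inclusion matrix of $t$-subspaces against $k$-subspaces of $\F_q^{k+t}$ is non-singular over $\mathbb Q$.
\end{theorem}

The absolute value of its determinant is denoted by $N$ throughout. The next theorem is the case $\delta=1/2$ of \cite[Theorem 1.2]{EGJ}.

\begin{theorem}[Ehard, Glock and Joos]\label{thm:EGJ}
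Let $r\geq2$, let $\varepsilon=1/(100r^2)$ and let $\Delta$ be sufficiently large. Let $H$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$ and at most $\exp(\Delta^{\varepsilon^2})$ hyperedges. Suppose we are given at most $\exp(\Delta^{\varepsilon^2})$ non-negative weight functions $w$ on the hyperedges, each with total weight $w(H)\geq\Delta^{3/2}\max w$. Then $H$ has a matching $M$ such that $w(M)=(1\pm\Delta^{-\varepsilon})w(H)/\Delta$ for each of these functions.
\end{theorem}

\subsection{Singer groups and random extensions}\label{sec:singer}

Until the end of the proof of Theorem~\ref{thm:lattice}, we fix $q,t,k,\lambda$ and let $d$ be large and coprime to $t$. Asymptotic notation refers to $d\to\infty$. Put
\[
n=q^d,\qquad \kappa=\binom kt_q,\qquad V=\F_{q^d}.
\]
An event is \emph{very likely} if it fails with probability $O(n^{-c})$ for every constant $c$. The \emph{Singer group} is $\F_{q^d}^*/\F_q^*$, acting by multiplication, and a Singer cycle is a generator of it. The group $G$ is either the Singer group or, when $d$ is prime, its extension by $\mathrm{Gal}(\F_{q^d}/\F_q)$, which is its normaliser in $\PGL_d(q)$. At most $d$ elements of $G$ map one given point to another.

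We refer to arbitrary subspaces of dimensions $t-1$, $t$ and $k$ as \emph{faces}, \emph{edges} and \emph{blocks}.

\begin{lemma}
The group $G$ is semiregular on the edges of $V$.
\end{lemma}

\begin{proof}
The scalars preserving an edge form a field whose degree over $\F_q$ divides $\gcd(d,t)=1$. So the Singer group is semiregular. In the normaliser, a non-trivial edge stabiliser therefore has order $d$. As $d\nmid[d]$, Sylow's theorem makes it conjugate to the Galois group. Since $d>|\GL_t(q)|$, an edge invariant under the Galois group would be fixed vectorwise. But the fixed field has dimension $1<t$.
\end{proof}

Let $\E$ be the set of $G$-orbits on edges and let $\ol T$ be the orbit of $T$. We identify subsets of $\E$ with their characteristic vectors, and write $\one$ for the all-ones vector. For a block $B$ put
\[
\partial B=\sum_{T\leq B}\ol T\in\Z^\E,
\]
where $T$ runs over edges, and extend $\partial$ linearly. Let $\Lambda$ be the subgroup generated by all the $\partial B$. By Theorem~\ref{thm:Kantor} we have $N\Z^\E\leq\Lambda$.

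A block is \emph{regular} if its edges lie in distinct orbits; it then has trivial stabiliser. If $B_1,\dots,B_r$ are regular blocks in distinct orbits and $\sum_i\partial B_i=\lambda\one$, then their orbits form a $G$-invariant $t$-$(d,k,\lambda)_q$ design.

The sparsity of a non-negative vector $J$ on $\E$ is measured by the \emph{norm}
\[
\|J\|=\frac1n\max_{S}\sum_{T\geq S}J(\ol T),
\]
where $S$ runs over faces and $T$ over edges. A single orbit has norm $O(d/n)$.

In the next two lemmas $F\leq X$ are fixed vector spaces. An \emph{extension} of a linear injection $\phi:F\to V$ is a linear injection $\psi:X\to V$ agreeing with $\phi$ on $F$.

\begin{lemma}\label{lem:ext}
Let $\psi$ be a uniformly random extension of $\phi$.
\begin{enumerate}[(a)]
\item If $T$ is an edge of $X$ not contained in $F$, and $J\geq0$, then $J(\ol{\psi T})$ has expectation $O(\|J\|)$. In particular, $\psi T$ lies in a given orbit with probability $O(d/n)$.
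\item With probability $1-O(d/n)$, we have $\ol{\psi T}\neq\ol{\psi T'}$ for all distinct edges $T,T'$ of $X$ not both contained in $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extending one dimension at a time, we may assume that $F\leq V$ and $\psi X=F+\langle v\rangle$, with $v$ uniform in $V\setminus F$. Each new edge has the form $S+\langle v+a\rangle$, where $S$ is a face of $F$ and $a\in F$. A given edge through $S$ arises from at most $q^t$ values of $v$, which proves (a).

For (b) it remains to compare two new edges. Suppose that a non-identity element $x\mapsto\gamma x^\sigma$ of $G$ maps $S+\langle v+a\rangle$ into $F+\langle v\rangle$, and take $0\neq s\in S$. Then $\gamma s^\sigma=c_1v+b_1$ and $\gamma(v+a)^\sigma=c_2v+b_2$ for some $c_i\in\F_q$ and $b_i\in F$. Hence
\[
(v+a)^\sigma=s^\sigma\,\frac{c_2v+b_2}{c_1v+b_1}.
\]
There are $O(d)$ equations of this form, so it suffices to show that each gives $O(1)$ values of $v$. If $\sigma=1$ the equation has degree at most $2$. It can hold identically only if $c_1=0$ and $b_1=c_2s$, and then $\gamma\in\F_q$, which is excluded. If $\sigma\neq1$ then $\sigma$ has fixed field $\F_q$. Either the right side is constant, so that $v$ is determined, or $v$ is a fixed point of a $\sigma$-semilinear bijection of the projective line over $\F_{q^d}$. Such a map with three fixed points is conjugate to $x\mapsto x^\sigma$, and so has exactly $q+1$.
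\end{proof}

\begin{lemma}\label{lem:greedy}
Let $\HH$ be a set of edges of $X$, none contained in $F$. Let $\mathcal F$ be a set of edges of $F$ such that each $T\cap F$, for $T\in\HH$, lies in a member of $\mathcal F$. Let $0<\omega\leq1$ and $n^{-1/2}\leq\theta=o(\omega^2)$. Suppose that $Z\subseteq\E$ and the injections $\phi_1,\dots,\phi_r:F\to V$ satisfy
\[
\|Z\|\leq\theta,\qquad\Big\|\sum_i\sum_{T\in\mathcal F}\ol{\phi_iT}\Big\|\leq\theta .
\]
Let $\X_i$ be a set containing a proportion at least $\omega$ of the extensions of $\phi_i$; it may depend on the earlier choices $\psi_1,\dots,\psi_{i-1}$. Then one can choose $\psi_i\in\X_i$, each with the property in Lemma~\ref{lem:ext}(b), so that the orbits $\ol{\psi_iT}$, for $1\leq i\leq r$ and $T\in\HH$, are distinct, lie outside $Z$, and form a set of norm $O(\theta/\omega)$.
\end{lemma}

\begin{proof}
First let each $\psi_i$ be an unrestricted random extension. Fix $T\in\HH$ and let $Y=T\cap F$ have dimension $j<t$. For an edge $T'$ of $V$, the probability that $g\psi_iT=T'$ is zero unless $g\phi_iY\leq T'$, and then it is $O(n^{j-t})$. Each $j$-subspace of $T'$ lies in $O(n^{t-1-j})$ faces. By the hypothesis on $\mathcal F$ and semiregularity, it therefore equals $g\phi_iY$ for $O(\theta n^{t-j})$ pairs $(i,g)$. So each orbit is used $O(\theta)$ times in expectation. For a face $S$, let $x_i$ be the number of edges through $S$ in the orbits used by $\psi_i$. We have shown that the expectations of the $x_i$ sum to at most $C\theta n$, for a constant $C$.

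Now choose the $\psi_i$ in turn, uniformly among the members of $\X_i$ that have the property in Lemma~\ref{lem:ext}(b) and avoid both $Z$ and the orbits already used. Stop if the used set has norm greater than $4C\theta/\omega$. Until then, Lemma~\ref{lem:ext} shows that the available proportion of extensions is at least $\omega-O(\theta/\omega)-O(d/n)\geq\omega/2$. Thus the conditional expectations of the $x_i$ sum to at most $\mu=2C\theta n/\omega$, while $0\leq x_i=O(d)$. By Freedman's inequality \cite{Fre}, $\sum x_i>2\mu$ with probability $\exp(-\Omega(\mu/d))$. A union bound over faces shows that it is very likely that we never stop.
\end{proof}

\section{Integral solutions}\label{sec:integral}

In this section we show that $\lambda\one\in\Lambda$ in the situations of Theorems~\ref{thm:main} and~\ref{thm:coprime}.

\begin{lemma}\label{lem:coprime}
If $\gcd(d,kt)=1$ and $t$-$(d,k,\lambda)_q$ is admissible, then $\lambda\one\in\Lambda$.
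\end{lemma}

\begin{proof}
Summing $\partial B$ over a design from Theorem~\ref{thm:KSS} gives $\lambda|G|\one\in\Lambda$. If $d$ is prime then every prime factor of $|G|$ is at least $d$. So $|G|$ is coprime to $N$, and we are done. Hence assume that $G$ is the Singer group, of order $[d]$.

The parameters $t$-$(d-1,k-1,\lambda[k-t])_q$ are admissible, since for $i<t$ their $i$th number in \eqref{eq:adm} is $\lambda_{i+1}[d-t]$. Fix a point $p$ and take such a design on $V/p$. (If $k-1=t$, take every $t$-subspace $\lambda$ times.) The preimages of its blocks cover an edge of $V$ exactly $\lambda[d-t]$ times if the edge contains $p$, and $\lambda[k-t]$ times otherwise. Each orbit has $[t]$ edges containing $p$ and $q^t[d-t]$ others. Summing $\partial B$ over the preimages gives
\[
\lambda[d-t]\big([t]+q^t[k-t]\big)\one=\lambda[d-t][k]\one\in\Lambda .
\]
The result follows because $[d-t][k]$ is coprime to $[d]$.
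\end{proof}

For $\lambda=1$, admissibility forces $\gcd(k,t-1)$ to divide $d$, so Theorem~\ref{thm:main} needs a further argument. Let $E=\F_{q^{t-1}}$, let $\ell$ be a prime dividing $[t-1]$, and let $\Z_{(\ell)}$ be the ring of rationals with denominator coprime to $\ell$. Note that $q$ is a unit of this ring.

Take an $E$-space of countably infinite dimension, and let $M_i$ be the free $\Z_{(\ell)}$-module on its $i$-dimensional $\F_q$-subspaces. For $i\leq j$, let $D_i:M_j\to M_i$ send a subspace to the sum of its $i$-subspaces. Then $D_hD_i=\binom{j-h}{i-h}_qD_h$ on $M_j$. Let $S_i$ be the submodule of $M_i$ on which $D_h$ vanishes for all $h<i$; it is enough to check $h=i-1$. In the next three lemmas $P=\langle g\rangle$ is any $\ell$-subgroup of $E^*/\F_q^*$, and $\Tr_P$ is the sum of its elements. The group $P$ is semiregular on points.

\begin{lemma}\label{lem:lift}
Let $i<j$ and suppose that $|P|$ divides $[j-i]$. Then every $P$-invariant $z\in S_i$ equals $D_iy$ for some $P$-invariant $y\in M_j$. In particular, taking $P=1$, we always have $S_i\leq D_iM_j$.
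\end{lemma}

\begin{proof}
Let $E'\leq E$ be the subfield of degree $\gcd(t-1,j-i)$ over $\F_q$, so that $P\leq E'^*/\F_q^*$. Let $X$ be a finite $E$-subspace containing the support of $z$, and let $W$ be a large finite $E$-subspace with $W\cap X=0$. If $A\leq X$ is an $i$-subspace and $\rho\in\Hom(W,A)$, then the largest $E'$-subspace of $\ker\rho$ has codimension at most $i(t-1)$ in $W$. Inside it choose an $E'$-subspace $Z_\rho$ of $\F_q$-dimension $j-i$, the choice depending only on that largest $E'$-subspace. Let $\chi$ be a non-trivial additive character of $\F_q$ and put
\[
y_A=q^{-i\dim W-i(j-i)}\sum_{\rho\in\Hom(W,A)}\ \sum_{h\in\Hom(A,W)}\chi(\tr\rho h)\,\big(\mathrm{graph}(h)\oplus Z_\rho\big).
\]
Grouping the non-zero scalar multiples of each $\rho$ shows that the coefficients lie in $\Z[1/q]$. Also $gy_A=y_{gA}$, so $y=\sum_Az(A)y_A$ is a $P$-invariant element of $M_j$.

Let $Y\leq X\oplus W$ be an $i$-subspace with projection $Y'$ on $X$. Its coefficient in $D_iy_A$ is zero unless $Y'\leq A$. If $\dim Y'<i$, the coefficient is the same for all $A\geq Y'$, as one sees from isomorphisms $A\to A'$ that fix $Y'$ vectorwise. Since $z\in S_i$, the coefficient of $Y$ in $D_iy$ is then zero. Otherwise $Y=\mathrm{graph}(h_0)$ for some $A$ and $h_0\in\Hom(A,W)$. For each $\rho$ there are $q^{i(j-i)}$ maps $h$ with $Y\leq\mathrm{graph}(h)\oplus Z_\rho$, and all have $\rho h=\rho h_0$. By orthogonality of characters, the coefficient of $Y$ in $D_iy_A$ is $1$ if $h_0=0$, and $0$ otherwise. Thus $D_iy=z$.
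\end{proof}

For $y\in M_j$ and a point $p$, let $y_p$ be the part of $y$ supported on subspaces containing $p$. Then $\sum_py_p=[j]y$.

\begin{lemma}\label{lem:trace}
If $y\in M_{i+1}$ is $P$-invariant and $z=D_iy$ lies in $S_i$, then $(1-[i])z\in\Tr_PS_i$.
\end{lemma}

\begin{proof}
If $i\geq1$ then $D_{i-1}y_p=D_{i-1}z_p$: in both, a subspace $Y$ has coefficient $z(Y+p)$ if $p\not\leq Y$, and $0$ otherwise. Hence $w(p)=D_iy_p-[2]z_p$ lies in $S_i$, as it trivially does when $i=0$. We have $w(gp)=gw(p)$ and
\[
\sum_pw(p)=\big([i+1]-[2][i]\big)z=(1-[i])z.
\]
The result follows because $P$ is semiregular on points.
\end{proof}

\begin{lemma}\label{lem:cohom}
Let $j\geq0$.
\begin{enumerate}[(a)]
\item If $\ell\nmid[j]$, then every $P$-invariant element of $S_j$ lies in $\Tr_PS_j$.
\item If $\ell\mid[j]$, then every $u\in S_j$ with $\Tr_Pu=0$ lies in $(g-1)S_j$.
\end{enumerate}
\end{lemma}

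\begin{proof}
We use induction on $j$, for all $P$ simultaneously. The case $j=0$ is clear.

(a) Let $z\in S_j$ be invariant. Put $x=[j]^{-1}\sum_pz_p$, where $p$ runs over representatives of the $P$-orbits on points. Then $\Tr_Px=z$. Moreover $D_hz_p=0$ for $h\leq j-2$, so $u=D_{j-1}x$ lies in $S_{j-1}$, and $\Tr_Pu=0$.

If $\ell\mid[j-1]$, then (b) and Lemma~\ref{lem:lift} give $x'\in M_j$ with $u=(g-1)D_{j-1}x'$. Then $x-(g-1)x'$ lies in $S_j$ and has trace $z$. Otherwise $\ell\nmid[2]$, since $[2]$ divides $[j]$ or $[j-1]$. By Lemma~\ref{lem:lift} choose $y_1\in M_{j+1}$ with $D_{j-1}y_1=u/[2]$. Then $x-D_jy_1$ lies in $S_j$, and so equals $D_jy_2$ for some $y_2\in M_{j+1}$. Now $z=D_j\Tr_P(y_1+y_2)$, and Lemma~\ref{lem:trace} applies because $1-[j]=-q[j-1]$ is a unit.

(b) As $M_j$ is a permutation module, $u=(g-1)y$ for some $y\in M_j$, and $D_iy$ is invariant for all $i<j$. If $y\notin S_j$, let $i<j$ be least with $z=D_iy\neq0$, so that $z\in S_i$. It suffices to find an invariant $y'\in M_j$ with $D_iy'=z$, since we can then replace $y$ by $y-y'$ and repeat with a larger $i$.

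If $\ell\nmid[i]$, write $z$ as a trace by (a), lift by Lemma~\ref{lem:lift}, and take the trace of the lift. Suppose that $\ell\mid[i]$. Then $i+1<j$, so $D_{i+1}y$ is invariant, and $D_iD_{i+1}y=[j-i]z$. By Lemma~\ref{lem:trace} we have $[j-i]z\in\Tr_PS_i$. Let $P'=\langle g^r\rangle$, where $r=|P:P'|$, be the subgroup of order $\gcd(|P|,[j-i])$. Since also $|P|z=\Tr_Pz$, we have $|P'|z=\Tr_Pw$ for some $w\in S_i$.

Put $s=1+g+\dots+g^{r-1}$. Then $\Tr_{P'}(z-sw)=0$, so by induction $z-sw\in(g^r-1)S_i\leq sS_i$. Thus $z=sz'$ with $z'\in S_i$, and $(g^r-1)z'=(g-1)z=0$. Lemma~\ref{lem:lift} gives a $P'$-invariant $y''\in M_j$ with $D_iy''=z'$, and we take $y'=sy''$.
\end{proof}

\begin{lemma}\label{lem:progression}
There is an infinite arithmetic progression of integers $d$, all coprime to $t$, for which $\one\in\Lambda$ when $G$ is the Singer group.
\end{lemma}

\begin{proof}
Let $N'$ be defined as $N$ was, with $t-1$ in place of $t$. Choose a multiple $c\geq t^2$ of $k!$ such that, for each prime $\ell$ dividing $N$ but not $q$, the $\ell$-part of $\ell N'[t-1][k-t+1]$ divides $[c]$. Let $d\equiv t-1\pmod c$ be large. Then $\gcd(d,t)=1$.

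The parameters $t$-$(d,k,1)_q$ are admissible. Indeed, for $s\leq k$ the interval $d-t+1,\dots,d-i$ begins with a multiple of $s$. It therefore contains at least as many multiples of $s$ as $k-t+1,\dots,k-i$, and every cyclotomic factor in the denominator of \eqref{eq:adm} cancels. So Theorem~\ref{thm:KSS} gives $[d]\one\in\Lambda$. It remains to show that $\one\in\Z_{(\ell)}\Lambda$ for each prime $\ell$ dividing both $N$ and $[d]$. By the choice of $c$, the numbers $[d]=[t-1]+q^{t-1}[d-t+1]$ and $[t-1]$ have the same $\ell$-part. Hence the Sylow $\ell$-subgroup $P$ of $G$ is that of $E^*/\F_q^*$.

Write $d_0=t-1+c=(t-1)m_0$. Let $X$ be an $E$-subspace of our infinite space with $E$-dimension $m_0$, and let $e_X\in M_t$ be the sum of its edges. Then $D_{t-1}e_X$ is $[c]$ times the sum of the faces of $X$. By Theorem~\ref{thm:Kantor} and the choice of $c$, there is $y_0\in M_k$ with
\[
|P|\,[k-t+1]\,D_{t-1}y_0=D_{t-1}e_X .
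\]
Thus $e_X-\Tr_PD_ty_0$ is an invariant element of $S_t$. As $\ell\nmid[t]$, Lemmas~\ref{lem:cohom}(a) and~\ref{lem:lift} give $y_X\in M_k$ with $e_X=\Tr_PD_ty_X$. This identity involves only a finite-dimensional $E$-space. So, for large $d$, it can be realised inside $V$ for every $E$-subspace $X\leq V$ of $E$-dimension $m_0$.

Let $y$ be the sum of the $y_X$ over all these $X$, and write $d=(t-1)m$. An edge whose $E$-span has $E$-dimension $r$ has coefficient $\binom{m-r}{m_0-r}_{|E|}$ in $\Tr_PD_ty$. Since $r\leq t\leq m_0$, this is a fixed rational polynomial in $q^d$ taking the value $1$ at $d=d_0$. It is therefore congruent to $1$ modulo $N\Z_{(\ell)}$, for each of our primes $\ell$, whenever $d\equiv d_0$ modulo a suitable multiple of $c$. For these $d$ the coefficients of $D_ty$ sum to $1$ modulo $N$ on every $P$-orbit, and hence $\partial y\equiv|G:P|\one$ modulo $N$. As $|G:P|$ is a unit and $N\Z^\E\leq\Lambda$, we are done.
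\end{proof}

\section{Absorbers}\label{sec:absorbers}

The aim of this section is Lemma~\ref{lem:absorber}. We begin with an exchange configuration built from the rank-metric codes of Delsarte \cite{Del78}; compare \cite{Kee,KSS}.

\begin{lemma}\label{lem:gadget}
There are a finite vector space $X_0$, sets $\Omega^+$ and $\Omega^-$ of blocks of $X_0$, and a block $Q_0\in\Omega^+$, with the following properties.
\begin{enumerate}[(a)]
\item The sets $\Omega^+$ and $\Omega^-$ cover the same edges, and each covers them exactly once.
\item For each edge $e\leq Q_0$ let $B_e\in\Omega^-$ contain $e$. Then $F_0=Q_0+\sum_eB_e$ has dimension $k+\kappa(k-t)$.
\item Every member of $\Omega^+\cup\Omega^-$ meets $F_0$ in a subspace of $Q_0$ or of some $B_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=\F_{q^k}\oplus\F_{q^k}$. For $c\in\{0,1\}$ let $\Omega_c$ be the set of graphs of the maps $x\mapsto cx^{q^t}+\sum_{i<t}a_ix^{q^i}$, where $a_i\in\F_{q^k}$. Counting roots, two members of the same set meet in dimension less than $t$, and members of different sets meet in dimension at most $t$. As $|\Omega_c|=q^{kt}$, each $\Omega_c$ covers exactly once the edges that meet the second summand trivially, and covers no others.

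Fix $Q_0\in\Omega_0$. For each edge $e\leq Q_0$ let $C_e\in\Omega_1$ contain $e$, so that $C_e\cap Q_0=e$. Take a new copy $(Y^e,\Omega_0^e,\Omega_1^e)$ and attach it to $Y$ by identifying a member of $\Omega_0^e$ with $C_e$. Let $X_0$ be the resulting space, in which $X_0/Y=\bigoplus_eY^e/C_e$. Put
\[
\Omega^+=\Omega_0\cup\bigcup_e\big(\Omega_0^e\setminus\{C_e\}\big),\qquad
\Omega^-=\big(\Omega_1\setminus\{C_e:e\leq Q_0\}\big)\cup\bigcup_e\Omega_1^e .
\]
Then (a) holds. Moreover $B_e\in\Omega_1^e$ and $B_e\cap Y=e$, which gives (b). Finally $F_0\cap Y=Q_0$ and $F_0\cap Y^e=B_e$, which gives (c).
\end{proof}

Let $\HH_0$ be the set of edges covered by $\Omega^+$. The members of $\Omega^+\cup\Omega^-$ other than $Q_0$ and the $B_e$ are called \emph{far}. They contain no edge of $Q_0$. Let $\eta$ be the number of edges of $X_0$, and fix the constants
\[
\beta=\frac1{300\kappa^2},\qquad\alpha=\frac\beta{4\eta},\qquad\delta=\frac1{10\kappa\,|\Omega^+\cup\Omega^-|}.
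\]

Let $R\subseteq\E$. An \emph{$R$-edge} is an edge whose orbit is in $R$, and an \emph{$R$-block} is a block all of whose edges are $R$-edges. A \emph{completion} of an edge $T$ is a block containing $T$ whose other edges are all $R$-edges. A subset of a finite set is \emph{$\pi$-random} if it contains each element independently with probability $\pi$.

\begin{lemma}\label{lem:count}
Let $R\subseteq\E$ be $\pi$-random, where $\pi\geq n^{-\alpha}$. Let $F\leq X$ be fixed spaces, let $\HH$ be a set of at most $\eta$ edges of $X$ not contained in $F$, and let $\X$ be a given set consisting of a proportion $x$ of the extensions of some $\phi:F\to V$. It is very likely that the proportion of extensions that lie in $\X$ and map $\HH$ to $R$-edges is $\pi^{|\HH|}(x+o(1))$, uniformly in $\phi$ and $\X$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ext}(b), the expected proportion is $\pi^{|\HH|}x+O(d/n)$. Adding or removing one orbit changes the proportion by at most the probability that a random extension uses that orbit. These probabilities are $O(d/n)$ and their sum is at most $\eta$. By McDiarmid's inequality \cite{McD}, a deviation of $n^{-1/3}$ has probability $\exp(-\Omega(n^{1/3}/d))$. Finally, $\pi^{|\HH|}\geq n^{-1/4}$.
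\end{proof}

Let $\G$ be a set of blocks. A subspace $Y$ with $\dim Y\leq t$ is \emph{good} for $\G$ if a proportion at least $1-\delta$ of the blocks containing $Y$ lie in $\G$. A block is \emph{clean} for $\G$ if all its subspaces of dimension at most $t$ are good. It is essential below that $\G$ does not depend on $R$.

\begin{lemma}\label{lem:correct}
Let $\G$ be given and let $R$ be $\pi$-random, where $\pi\geq n^{-\alpha}$. The following is very likely. For every subgroup $\cS\leq\Z^\E$ that contains $\partial B$ for all $R$-blocks $B\in\G$, there is a homomorphism $f:\Z^\E\to\Z^\E/\cS$ which agrees with the quotient map on $R$ and satisfies $f(\partial Q)=0$ for every clean block $Q$.
\end{lemma}

\begin{proof}
We use $n^{O(1)}$ instances of Lemma~\ref{lem:count}, and fix an $R$ satisfying all of them. For an edge $T$ let $\xi_T=\ol T-\partial B+\cS$, where $B$ is a uniformly random completion of $T$. Its distribution depends only on $\ol T$. Put $f(\ol T)=\ol T+\cS$ if $\ol T\in R$, and otherwise let $f(\ol T)$ be a most probable value of $\xi_T$. If $T$ is a good $R$-edge, then a proportion at least $1-\delta-o(1)$ of its completions are $R$-blocks in $\G$. So in this case too, $f(\ol T)$ is the most probable value of $\xi_T$.

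Let $Q$ be clean and identify it with $Q_0$. Under a random extension to $X_0$, a far block $B$ becomes uniform among the blocks meeting $Q$ exactly in $B\cap Q_0$. These are all but $o(1)$ of the blocks through that good subspace. So all far blocks map into $\G$ with probability at least $1-1/(10\kappa)-o(1)$. By Lemma~\ref{lem:count}, the same holds for an extension $\psi$ chosen uniformly among those that map all members of $\HH_0$ not in $Q_0$ to $R$-edges. When this happens, Lemma~\ref{lem:gadget}(a) gives
\[
\partial Q-\sum_e\partial(\psi B_e)\in\cS .
\]

We claim that the distribution of $(\psi B_e)_e$ is within $o(1)$, in total variation, of that of independent uniform completions. Among all tuples of blocks through the respective edges $e$, the tuples of completions form a proportion at least $n^{-1/4}/2$, and those violating the dimension condition in Lemma~\ref{lem:gadget}(b) form a proportion $O(1/n)$. Each remaining tuple of completions comes from the same number of injections of $F_0$. By Lemma~\ref{lem:gadget}(c), the only members of $\HH_0$ in $F_0$ are edges of the $B_e$. So Lemma~\ref{lem:count} shows that these injections all extend to asymptotically the same number of maps $\psi$. This proves the claim.

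Consequently, independent copies of the $\xi_e$ sum to zero with probability at least $1-1/(5\kappa)$. Conditioning on all but one of them shows that each $\xi_e$ takes some value with at least this probability, and that value must be $f(\ol e)$. Since $(\kappa+1)/(5\kappa)<1$, these $\kappa+1$ events can occur together. Hence $\sum_ef(\ol e)=0$.
\end{proof}

The next lemma is the central step. It provides very few blocks which generate, modulo $N$, all the vectors of $\Lambda$ supported on $R$.

\begin{lemma}\label{lem:generate}
There are a number $\pi$ with $n^{-\alpha}\leq\pi\leq d^{O(1)}n^{-\alpha}$, a set $R\subseteq\E$ and a set $\Q_1$ of $R$-blocks such that:
\begin{enumerate}[(a)]
\item $\|R\|=O(\pi)$, and the completions of any edge form a proportion at least $\pi^{\kappa-1}/2$ of the blocks containing it;
\item the entries of $\sum_{B\in\Q_1}\partial B$ are at most $d^{O(1)}$;
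\item every vector of $\Lambda$ supported on $R$ is congruent modulo $N$ to an integer combination of the $\partial B$ with $B\in\Q_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $R\subseteq\E$ and a set $\T$ of block orbits, let $\cS(R,\T)$ be generated by $N\Z^\E$ and the vectors $\partial B$ for $R$-blocks $B$ whose orbit is in $\T$. For a block $B$ let $R_B$ be $R$ together with the orbits of the edges of $B$. Define
\[
\fail(B;\pi,\tau)=\Pr\big(\partial B\notin\cS(R_B,\T)\big),
\]
where $R$ is $\pi$-random and $\T$ is independently $\tau$-random. Equivalently, this is the probability that $\partial B\notin\cS(R,\T)$ given that $B$ is an $R$-block. It is non-increasing in $\pi$ and $\tau$. Taking unions of $u$ independent copies of $(R,\T)$ gives
\begin{equation}\label{eq:amplify}
\fail(B;u\pi,u\tau)\leq\fail(B;\pi,\tau)^u .
\end{equation}
For $0\leq j\leq t+1$ put
\[
\pi_j=d^{3j}n^{-\alpha},\qquad\tau_j=d^{3j+2}n^{\alpha(\kappa-1)+t-k},\qquad\G_j=\{B:\fail(B;\pi_j,\tau_j)\leq\tfrac12\}.
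\]
Then $\pi_j$ and $\tau_j$ are $o(1)$, and $\tau_j\geq d^2\pi_j^{1-\kappa}n^{t-k}$. The sets $\G_0\subseteq\G_1\subseteq\cdots$ are not random.

\medskip\noindent\emph{Claim.} For $0\leq j\leq t$, uniformly over subspaces $Y$ of dimension at most $j$, all but a proportion $o(1)$ of the blocks containing $Y$ lie in $\G_j$.
\medskip

We use the following sampling bound. If a list of elements of a finite abelian group $\Gamma$ is sampled $\tau$-randomly, then the expected number of terms outside the subgroup generated by the sample is at most $\tau^{-1}\log_2|\Gamma|$. To see this, read the list in order, and call a term new if it is not generated by the earlier sampled terms. Each new term is sampled with probability $\tau$, independently of the past, and at most $\log_2|\Gamma|$ new terms are sampled. Every term outside the final subgroup is new.

For $j=0$, apply this bound to the orbits of $R$-blocks, in the group $(\Z/N\Z)^R$. Each orbit has at most $|G|$ blocks, the expectation of $|G||R|$ is $O(\pi_0n^t)$, and each block is an $R$-block with probability at least $\pi_0^\kappa$. Hence
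\[
\pi_0^\kappa\sum_B\fail(B;\pi_0,\tau_0)=O(\pi_0n^t/\tau_0).
\]
So the sum is $O(n^k/d^2)$, which proves the case $j=0$.

Now let $1\leq j\leq t$, assume the claim for $j-1$, and let $\dim Y=j$. The words good and clean refer to $\G_{j-1}$. Fix a positive integer $m$. Given linear functionals $\rho_1,\dots,\rho_m$ on $V$, none vanishing on $Y$, and vectors $z_1,\dots,z_m$, put
\[
a_I(x)=x+\sum_{i\in I}\rho_i(x)z_i\qquad(I\subseteq\{1,\dots,m\}).
\]
Call a block $B\geq Y$ \emph{movable} if
\begin{enumerate}[(i)]
\item every edge of $B$ not containing $Y$ lies in some $\ker\rho_i$, and
\item $a_IB$ is a clean block for every $I\neq\emptyset$.
\end{enumerate}

Choose $B\geq Y$, the $\rho_i$ and the $z_i$ independently and uniformly. A given edge not containing $Y$ lies in $\ker\rho_i$ with probability at least $q^{-t-1}$. So (i) fails with probability at most $\varepsilon_m=\kappa(1-q^{-t-1})^m$.

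With probability $1-o(1)$ the space $W=B+\langle z_1,\dots,z_m\rangle$ has dimension $k+m$, and it is then the image of a random extension of $Y$. Consider one of its $O(1)$ subspaces $U$ with $\dim U\leq t$ and $U\not\geq Y$. It is uniform among the subspaces of its dimension that meet $Y$ exactly in $U\cap Y$, and $\dim(U\cap Y)<j$. By induction and Markov's inequality, $U$ is good with probability $1-o(1)$. For $I\neq\emptyset$, the block $a_IB$ lies in $W$ and meets $B$ in $B\cap\bigcap_{i\in I}\ker\rho_i$, so it does not contain $Y$. Hence (ii) holds with probability $1-o(1)$. We may therefore fix the $\rho_i$ and $z_i$ so that all but a proportion $\varepsilon_m+o(1)$ of the blocks through $Y$ are movable.

Let $R$ be $\pi_j$-random and let $\T',\T''$ be $(\tau_j/2)$-random, all independent. By \eqref{eq:amplify} with $u=d^2$ and a union bound, it is very likely that $\cS=\cS(R,\T')$ contains $\partial B$ for every $R$-block $B\in\G_{j-1}$. So it is very likely that Lemma~\ref{lem:correct} provides a homomorphism $f$. For a movable $R$-block $B$ we then have
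\[
\partial B+\cS=f(\partial B)=\sum_I(-1)^{|I|}f(\partial a_IB)=\sum_{Y\leq T\leq B}\ \sum_I(-1)^{|I|}f(\ol{a_IT}).
\]
The second equality follows from (ii). The third follows from (i), because for an edge $T\leq\ker\rho_i$ the terms for $I\not\ni i$ and $I\cup\{i\}$ cancel. The inner sum depends on $T$ but not on $B$. Thus the images of all the movable $R$-blocks lie in a subgroup of $\Z^\E/\cS$ of order at most $N^r$, where $r$ is the number of $R$-edges containing $Y$.

The expectation of $r$ is $O(\pi_jn^{t-j})$, and each block orbit has $O(d)$ members containing $Y$. Apply the sampling bound to $\T''$ and the orbits of movable $R$-blocks. Since $\T'\cup\T''$ has density at most $\tau_j$, we obtain
\[
\pi_j^\kappa\sum_{B\text{ movable}}\fail(B;\pi_j,\tau_j)=O(d\,\pi_jn^{t-j}/\tau_j),
\]
the failures of the very likely events making a negligible contribution. So the sum is $O(n^{k-j}/d)$, whereas $Y$ lies in $\Theta(n^{k-j})$ blocks. Hence the proportion of these blocks outside $\G_j$ is at most $\varepsilon_m+o(1)$. As $m$ was arbitrary, the claim follows.

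By the case $j=t$, every block is clean for $\G_t$. Let $\pi=\pi_{t+1}$, let $R$ be $\pi$-random and let $\T$ be $\tau_{t+1}$-random. Let $\Q_1$ contain one block from each orbit of $R$-blocks in $\T$. As before, it is very likely that Lemma~\ref{lem:correct} applies to $\G_t$ and $\cS(R,\T)$. The resulting $f$ vanishes on $\Lambda$ and is the quotient map on vectors supported on $R$, which gives (c). Lemma~\ref{lem:count} gives (a), and also shows that each edge has $O(\pi^{\kappa-1}n^{k-t})$ completions. Since $\tau_{t+1}\pi^{\kappa-1}n^{k-t}=d^{O(1)}$, Chernoff's bound gives (b).
\end{proof}

\begin{lemma}\label{lem:absorber}
Let $R$ and $\pi$ be as in Lemma~\ref{lem:generate}. There are a set $A\subseteq\E\setminus R$ with $\|A\|\leq d^{O(1)}\pi$, and a set $\A$ of blocks for which $\sum_{B\in\A}\partial B$ has entries at most $d^{O(1)}$, with the following property. Whenever $L\subseteq R$ and $L\in\Lambda$, the vector $A+L$ is the sum of $\partial B$ over some subset of $\A$.
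\end{lemma}

\begin{proof}
By Lemma~\ref{lem:greedy}, extend one edge from each orbit in $R$ to a $(k+t)$-subspace, so that the new edges lie in distinct orbits outside $R$, forming a set of norm $O(\pi)$. Let $\Q$ consist of $\Q_1$ and all the blocks of these subspaces.

Let $L\subseteq R$ lie in $\Lambda$. By Lemma~\ref{lem:generate} we have $L=\partial\Phi_1+NJ_1$, where $\Phi_1$ is a combination of members of $\Q_1$ with coefficients in $\{0,\dots,N-1\}$. The vector $J_1$ is then supported on $R$ and has entries of size at most $d^{O(1)}$. Applying Theorem~\ref{thm:Kantor} in our $(k+t)$-subspaces gives $L=\partial\Phi$, where $\Phi\in\Z^\Q$ has entries of size at most some integer $c=d^{O(1)}$ independent of $L$. Put $J=c\sum_{Q\in\Q}\partial Q$. Then $J$ has entries at most $d^{O(1)}$ and norm at most $d^{O(1)}\pi$, and
\begin{equation}\label{eq:positive}
J-L=\sum_{Q\in\Q}(c-\Phi(Q))\,\partial Q,\qquad c-\Phi(Q)\geq0 .
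\end{equation}

Give each orbit $O\in\E$ a representative $T_O$ and $J(O)$ labels, called its \emph{ports}. A \emph{request} is a block $Q\in\Q$ together with distinct ports $p(e)$, one for each edge $e\leq Q$, such that $p(e)$ belongs to $\ol e$. Each port occurs in at most $d^{O(1)}$ requests.

Use Lemma~\ref{lem:greedy} to choose, for every port $p$ of every orbit $O$, a block $C_p\geq T_O$. We do this so that the sets $A_p=\partial C_p-O$ are pairwise disjoint, avoid $R$, and have total norm at most $d^{O(1)}\pi$. In a request, let $C(e)$ be the image of $C_{p(e)}$ under the element of $G$ taking $T_{\ol e}$ to $e$. We also require
\begin{equation}\label{eq:free}
\dim\Big(Q+\sum_eC(e)\Big)=k+\kappa(k-t)
\end{equation}
for every request. When $C_p$ is chosen, this asks it to meet each of at most $d^{O(1)}$ given subspaces of bounded dimension only in $T_O$. That excludes a proportion $o(1)$ of the choices, so Lemma~\ref{lem:greedy} applies with $\omega=1/2$.

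By \eqref{eq:free}, each request $r$ gives an injection $F_0\to V$ taking $Q_0$ to $Q$ and the $B_e$ to the corresponding $C(e)$. Apply Lemma~\ref{lem:greedy} to these injections. Here $\HH$ consists of the members of $\HH_0$ not in $F_0$, and $\mathcal F$ consists of the edges of the $B_e$, which include those of $Q_0$. The hypothesis relating them holds by Lemma~\ref{lem:gadget}(c), and we may take $\theta=d^{O(1)}\pi$. We obtain extensions $\psi_r$ for which the sets $A_r=\sum_{T\in\HH}\ol{\psi_rT}$ are disjoint from each other, from $R$ and from the $A_p$. By Lemma~\ref{lem:gadget},
\begin{equation}\label{eq:switch}
A_r=\sum_{B\in\Omega^-\text{ far}}\partial(\psi_rB),\qquad
A_r+\sum_eA_{p(e)}=\sum_{B\in\Omega^+\text{ far}}\partial(\psi_rB).
\end{equation}
Let $A$ be the union of all the $A_p$ and $A_r$. Let $\A$ consist of the $C_p$ and the images of the far blocks. Both have the stated bounds.

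Given $L$, choose one port $p$ of each $O\in L$, and use $O+A_p=\partial C_p$. By \eqref{eq:positive} this is possible, and the remaining ports can be partitioned into the port sets of requests. Use the second identity of \eqref{eq:switch} for these requests, and the first for all the others. The total is $A+L$.
\end{proof}

\section{Main results}\label{sec:main}

We first show that an integral solution of the orbit equations implies a design.

\begin{theorem}\label{thm:lattice}
Let $G$ be as in Section~\ref{sec:singer}, with $d$ sufficiently large and coprime to $t$. If $\lambda\one\in\Lambda$, then there is a $G$-invariant $t$-$(d,k,\lambda)_q$ design.
\end{theorem}

\begin{proof}
Take $R$, $\pi$, $A$ and $\A$ from Lemmas~\ref{lem:generate} and~\ref{lem:absorber}. Put $K=\E\setminus(A\cup R)$ and $J=\lambda\one-A-R=(\lambda-1)\one+K$.

We begin with a fractional solution for $J$. Let $b=\binom{d-t}{k-t}_q$ and give each $K$-block weight $1/b$. As $\|A+R\|=o(1)$, Lemma~\ref{lem:ext}(a) shows that the blocks through a $K$-edge $T$ have total weight $1-\varepsilon_T$, where $\varepsilon_T=o(1)$ uniformly. It also shows that all but $o(1)$ of the $(k+t)$-subspaces $W\geq T$ contain only $K$-edges. For each such $W$, Theorem~\ref{thm:Kantor} gives a unique weighting of the blocks of $W$ with total $1$ on $T$ and $0$ on every other edge. For every $K$-edge $T$, add $\varepsilon_T$ times the average of these weightings.

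A block meets $O(n^{t-i})$ edges $T$ in dimension $i$, and for each of them it lies in a proportion $O(n^{i-k})$ of the spaces $W$. So its weight changes by $o(n^{t-k})$, and only $K$-blocks are affected. Finally, add $(\lambda-1)/b$ to every block. The result is a $G$-invariant weighting $w$ with
\[
0\leq w(B)=O(n^{t-k}),\qquad\sum_{B\geq T}w(B)=J(\ol T)\quad\text{for all edges }T.
\]

Call a block \emph{eligible} if it is regular and its orbit does not meet $\A$. By Lemmas~\ref{lem:ext}(b) and~\ref{lem:absorber}, the other blocks through any edge have total weight at most $d^{O(1)}/n$. For a $\kappa$-subset $h\subseteq\E$, let $w'(h)$ be the sum of $w(B)$ over representatives of the orbits of eligible blocks with $\partial B=h$. For distinct $O,O'\in\E$ we have
\[
\Big|\sum_{h\ni O}w'(h)-J(O)\Big|\leq d^{O(1)}/n,\qquad\sum_{h\ni O,O'}w'(h)=O(d/n),
\]
the second estimate coming from Lemma~\ref{lem:ext}(a).

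Form a hypergraph with $J(O)$ vertices for each $O\in\E$. Select each $h$ independently with probability $n^{1/2}w'(h)$, and make it a hyperedge by choosing a random vertex for each $O\in h$. By Chernoff's bound we may assume that all degrees are $n^{1/2}\pm n^{1/3}$ and all codegrees are at most $d^2$. For each face $S$, weight a vertex by the number of edges through $S$ in its orbit, and weight a hyperedge by the sum over its vertices. Each hyperedge has weight $O(d)$, and their total weight is $\Theta(n^{3/2})$. Apply Theorem~\ref{thm:EGJ} with $r=\kappa$ and $\Delta=n^{1/2}+n^{1/3}$. For every $S$, the resulting matching covers all but a proportion $O(n^{-1/(200\kappa^2)})$ of the vertex weight. So there is a set $\B_1$ of eligible blocks in distinct orbits with
\[
J'=J-\sum_{B\in\B_1}\partial B\geq0,\qquad\|J'\|\leq n^{-\beta}.
\]

List a representative of each orbit $O$ exactly $J'(O)$ times. For each listed edge, consider its completions whose orbits do not meet $\A\cup\B_1$. They form a proportion at least $\omega=\pi^{\kappa-1}/4$ of the blocks through it. Since $n^{-\beta}=o(\omega^2)$, Lemma~\ref{lem:greedy} gives a regular such completion for each listed edge, with no orbit of $R$ used twice for the new edges. In particular these completions lie in distinct orbits. Call the set of them $\B_2$, and let $L$ be the part of $R$ not used for the new edges. Then
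\[
\lambda\one=A+L+\sum_{B\in\B_1\cup\B_2}\partial B .
\]

Lemma~\ref{lem:absorber}, applied to the empty set, shows that $A\in\Lambda$. Hence $L\in\Lambda$, and so $A+L=\sum_{B\in\B_3}\partial B$ for some $\B_3\subseteq\A$. As $A+L$ has entries $0$ and $1$, the members of $\B_3$ are regular and lie in distinct orbits. These orbits avoid $\B_1\cup\B_2$ by construction. The orbits of the members of $\B_1\cup\B_2\cup\B_3$ form the required design.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:coprime}]
Theorem~\ref{thm:main} follows from Lemma~\ref{lem:progression} and Theorem~\ref{thm:lattice}. In Theorem~\ref{thm:coprime}, admissibility is necessary for any design. It is sufficient, for both choices of $G$, by Lemma~\ref{lem:coprime} and Theorem~\ref{thm:lattice}.
\end{proof}

The conventions of Section~\ref{sec:singer} on $d$, $V$ and $G$ now end. For Theorem~\ref{thm:converse} we use Hering's theorem in the form of \cite[Appendix 1]{Lie}. Let $V$ have dimension greater than $6$ over a prime field, and let $H\leq\GL(V)$ be transitive on the non-zero vectors. Then either $H\leq\GaL_1(|V|)$, or $V=\LL^m$ for a field $\LL$ and some $m\geq2$, and $H$ has a normal subgroup $\SL_m(\LL)$, $\Sp_m(\LL)$ or $G_2(\LL)$ in its natural action. In the last case $m=6$ and $|\LL|$ is even.

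\begin{proof}[Proof of Theorem~\ref{thm:converse}]
The stabiliser $H$ of the design contains the scalars, so it is transitive on non-zero vectors. Suppose it has one of the normal subgroups $H_0$ just listed. As $H_0$ is perfect, it is $\F_q$-linear. Its endomorphism ring is $\LL$, so $\LL=\F_{q^l}$ with $d=lm$. A long root subgroup of $H_0$ has the form $\{1+a\nu:a\in\LL\}$, where $\nu$ is $\LL$-linear and $\nu^2=0$. The rank of $\nu$ over $\LL$ is $2$ for $G_2(\LL)$, and $1$ otherwise. Note that an automorphism fixing a $t$-subspace fixes the unique block of the design containing it.

We claim that a block $B$ of the design containing a $t$-subspace $T\leq\ker\nu$ lies in $\ker\nu$. If $l>k$, then $B$ is fixed by the root subgroup, so it contains $\LL\nu(B)$, and this forces $\nu(B)=0$. If $l\leq k$, then $m$ is large and $H_0$ is $\SL_m(\LL)$ or $\Sp_m(\LL)$. Under the pointwise stabiliser of $\LL T$, every vector outside $\LL T$ has an orbit of length at least $|\LL|^{m-t}-|\LL|^t>q^k$; in the symplectic case this follows from Witt's theorem. Hence $B\leq\LL T\leq\ker\nu$, as claimed.

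Choose $v$ with $z=\nu(v)\neq0$, and a $(t-1)$-subspace $S$ with $z\in S\leq\ker\nu$. Let $B$ be the block containing $S+\langle v\rangle$. By the claim $B\cap\ker\nu=S$, so $\dim\nu(B)=k-t+1\geq2$. If $az\in S$, then $1+a\nu$ fixes $S+\langle v\rangle$, and hence fixes $B$. Thus
\begin{equation}\label{eq:root}
a\,\nu(B)\leq S\quad\text{whenever $a\in\LL$ and $az\in S$.}
\end{equation}

If $m\geq3$, then $\ker\nu/\nu(V)$ has dimension at least $d/3$, so we can choose $S$ with $S\cap\nu(V)=\langle z\rangle$. Now \eqref{eq:root} with $a=1$ gives $\dim\nu(B)\leq1$, a contradiction. If $m=2$, write $\LL=\F_q(\gamma)$ and choose $S=\langle z,\gamma z,\dots,\gamma^{t-2}z\rangle$. Since $\nu(B)\leq S$ has dimension at least $2$, it contains $h(\gamma)z$ for a polynomial $h$ of some degree $e$ with $1\leq e\leq t-2$. Taking $a=\gamma^{t-1-e}$ contradicts \eqref{eq:root}, because $l>t$.
\end{proof}

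The last proof starts from a generic subspace of $\LL^t$, as does the template of \cite{KSS}. We use all of its non-zero $\LL$-linear images, including those of smaller dimension.

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
Let $\mu=\prod_{i<t}\binom{k-i}{t-i}_q$. By Theorem~\ref{thm:KSS}, fix a large $K$ such that a $t$-$(K-i,k,\mu q^{ti})_q$ design exists for each $0\leq i<t$. Let $\LL=\F_{q^l}$. For large $l$ there is a $K$-dimensional $\F_q$-subspace $W\leq\LL^t$ such that:
\begin{enumerate}[(i)]
\item any $t$ vectors of $W$ that are independent over $\F_q$ form an $\LL$-basis of $\LL^t$;
\item if $u_1,\dots,u_{2t},u_1',\dots,u_{2t}'\in W$ are independent over $\F_q$, then the pairs $(u_i,u_i')$ form an $\LL$-basis of $\LL^{2t}$.
\end{enumerate}
Indeed, for the image of a random linear map $\F_q^K\to\LL^t$, these conditions ask that a bounded number of determinants be non-zero, and each vanishes with probability at most $2t/|\LL|$.

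By (i), a proper $\LL$-subspace $Z<\LL^t$ meets $W$ in some dimension $i<t$. For each $Z$ fix a $t$-$(K-i,k,\mu q^{ti})_q$ design on $W/(W\cap Z)$. Let $V=\LL^m$. A non-zero $\LL$-linear map $\phi:\LL^t\to V$ carries the design belonging to $\ker\phi$ to a design on $\phi W$, with block set $\B_\phi$ say. We have $\B_{c\phi}=\B_\phi$ for $c\in\F_q^*$, and $\B_{g\phi}=g\B_\phi$ for $g\in\GL_m(\LL)$. Let $\B$ be the union of the $\B_\phi$, for the moment with multiplicities, where $\phi$ is taken modulo $\F_q^*$.

Fix an ordered basis of a $t$-subspace $T\leq V$. By (i), each independent $t$-tuple of $W$ is mapped to this basis by exactly one $\phi$. Conversely, a map $\phi$ with $T\leq\phi W$ and $\dim(W\cap\ker\phi)=i$ arises from exactly $q^{ti}$ tuples, and $\B_\phi$ covers $T$ exactly $\mu q^{ti}$ times. Hence $\B$ covers $T$ exactly
\[
\lambda=\frac{\mu}{q-1}\prod_{i=0}^{t-1}(q^K-q^i)
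\]
times.

We now show that no block is repeated. If $\B_\phi$ and $\B_{\phi'}$ share a block, then there are a $k$-subspace $U\leq W$ and a linear injection $h:U\to W$ with $\phi=\phi'h$ on $U$. The pairs $(u,hu)$ lie in the kernel of the non-zero $\LL$-linear map $(x,y)\mapsto\phi x-\phi'y$. Take a maximal list $u_1,\dots,u_r\in U$ such that $u_1,hu_1,\dots,u_r,hu_r$ are independent, and let $W_0$ be their span. By (ii) we have $r<2t$, so $\dim W_0\leq4t-2$.

By maximality, each $u\in U\setminus W_0$ satisfies $hu\equiv c_uu$ modulo $W_0$, for some $c_u\in\F_q$. If $u$ and $u'$ are independent modulo $W_0$, then $c_u=c_{u+u'}=c_{u'}$. The image of $U$ in $W/W_0$ has dimension at least $2$, so $c_u$ is a constant $c$, and $(h-c)U\leq W_0$. Thus $h=c$ on a subspace of dimension at least $k-4t+2\geq t$. By (i) this subspace spans $\LL^t$, so $\phi=c\phi'$, as required.

Therefore $(V,\B)$ is a $\GL_m(\LL)$-invariant design. It is non-trivial for large $l$, since $\lambda$ does not depend on $l$ or $m$. Finally, two maps $\phi$ with the same kernel lie in the same $\GL_m(\LL)$-orbit. So the number of block orbits is at most $\binom Kk_q$ times the number of $\LL$-subspaces of $\LL^t$, which does not depend on $m$.
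\end{proof}

\end{document}
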